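\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\bs}{\backslash}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theor em]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{Remark}{Remark}

\title[Lattices of minimal covolume in Kac--Moody groups]{Lattices of minimal covolume in complete Kac--Moody groups of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
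Let $G$ be a complete Kac--Moody group over $\F_q$ whose Weyl group is infinite, irreducible and $2$--spherical. Under explicit lower bounds on $q$ and on its characteristic, we prove a Kazhdan--Margulis theorem for $G$: there is an open subgroup which every lattice meets trivially after conjugation. We then compute the minimum of the covolumes of all lattices in $G$. It is attained by a spherical parabolic subgroup of the minimal Kac--Moody group, and by no cocompact lattice. In the affine and compact hyperbolic cases we also show that a closed subgroup of finite covolume is either discrete or of finite index. The proofs take place in the building, and use neither arithmeticity nor any assumption on the torsion of lattices.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

By a theorem of Kazhdan and Margulis \cite{KM}, the lattices in a simple Lie group cannot have arbitrarily small covolume. It thus makes sense to look for the smallest one, as Siegel \cite{Si} had done for $SL_2(\mathbb{R})$. Over the field $K=\F_q(\!(t^{-1})\!)$ the lower bound is due to Raghunathan \cite{Ra}, and the minimum was found by Lubotzky \cite{L} for $SL_2(K)$ and by Salehi Golsefidy \cite{SG} for Chevalley groups of higher rank. For the full automorphism groups of trees and of right-angled buildings, on the other hand, there is in general no lower bound \cite{BK,Th}.

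Complete Kac--Moody groups over finite fields lie between these two families. They have the combinatorial structure of simple groups over $K$, and contain lattices once $q$ is large \cite{CG,R1}, but outside the affine case no arithmeticity theorem or volume formula is available for their lattices. Capdeboscq and Thomas \cite{CT} studied the minimal covolume in rank $2$, and determined it subject to a conjecture on elements of order $p$. For a different completion, still in rank $2$, the corresponding statement on $p$--elements was proved by Capdeboscq, Hristova and Rumynin \cite{CHR}. As far as we know, no lower bound on covolumes has been established in any complete Kac--Moody group of indefinite type and rank at least $3$. In this paper we solve both the Kazhdan--Margulis problem and Siegel's problem for $2$--spherical groups over large fields.

Throughout, $A=(a_{ij})_{i,j\in S}$ is an indecomposable generalised Cartan matrix of size $n=|S|$. We assume that its Weyl group $W$ is infinite and that $A$ is \emph{$2$--spherical}, meaning that $a_{ij}a_{ji}\le 3$ for $i\ne j$. Thus $n\geq 3$. Let $\Lambda$ be a minimal split Kac--Moody group of type $A$ over $\F_q$, where $q$ is a power of the prime $p$. Let $T$ be its standard torus, $X$ its positive building and $G$ its completion in the building topology \cite{CR}. We normalise the Haar measure $\mu$ on $G$ so that chamber stabilisers have measure $1$. A lattice $\G<G$ then has covolume $\mu(\G\bs G)=\sum|\G_c|^{-1}$, where $c$ runs over representatives of the $\G$--orbits of chambers.

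A subset $J\subseteq S$ is \emph{spherical} if $W_J$ is finite. In this case $N_J$ denotes the number of roots in $\Phi_J^+$, the set of positive roots supported on $J$. Let $N$ be the largest of the numbers $N_J$, let $h$ be the largest Coxeter number of a connected spherical subdiagram, and put
\[
\kappa=\max\{-\la\gamma,\alpha_j^\vee\ra \mid J\text{ spherical},\ \gamma\in\Phi_J^+,\ j\notin J\}.
\]
Note that $\kappa\le 3(h-1)$. Our standing hypothesis on the field is:
\begin{equation}\tag{$*$}\label{e:hyp}
\begin{gathered}
q\ge 36n^2,\ \text{ and either } p\ge 4h,\\
\text{or $A$ is symmetrisable and } p>\max(3,\kappa).
\end{gathered}
\end{equation}
In both cases $p\ge5$ and $p>\kappa$. For a given $A$, hypothesis \eqref{e:hyp} holds for every field of large enough characteristic. For the affine types, where $\kappa\le 4$, and for $E_{10}$, where $\kappa=2$, it asks only that $p\ge 5$ and $q\ge 36n^2$.

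\subsection{A Kazhdan--Margulis theorem}

The stabiliser $G_R$ of a spherical residue $R$ of $X$ has a largest normal pro--$p$ subgroup $Q_R$, which is open, and $G_R/Q_R$ is a finite reductive group. Our first result describes the ``thick part'' of an arbitrary lattice.

\begin{theorem}\label{t:thick}
Assume \eqref{e:hyp}, and let $\G$ be a lattice in $G$. There are a spherical subset $J\subset S$ and a non-empty, gallery-connected, $\G$--invariant union $\cC$ of $J$--residues of $X$ such that:
\begin{enumerate}
\item for each $J$--residue $R\subseteq\cC$ we have $\G\cap Q_R=1$, and the image of $\G_R$ in $G_R/Q_R$ contains all the $p$--elements of that group; and
\item the chambers of $\cC$ contribute a proportion at least $1-3n/\sqrt q$ of the covolume of $\G$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:KM}
Assume \eqref{e:hyp}.
\begin{enumerate}
\item There is an open subgroup $V<G$ such that every lattice in $G$ has a conjugate meeting $V$ trivially.
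\item Every lattice in $G$ has covolume at least $|T|^{-1}q^{-N}$.
\item There is a constant $C=C(G)$ such that every lattice $\G<G$ is generated by at most $C\mu(\G\bs G)$ elements.
\end{enumerate}
\end{corollary}

\noindent In particular, $G$ has no infinite ascending chain of lattices. Part (3) is the analogue of a theorem of Gelander \cite{Ge} for Lie groups.

We prove these results in Section \ref{s:thick}. The starting point, in the spirit of \cite{KM} and \cite{L}, is to choose a chamber whose stabiliser in $\G$ has the smallest possible $p$--part. Such a chamber determines a residue $R$, and the main step is to show that $\G\cap Q_R$ does not change when $R$ is replaced by most of its neighbours. This rests on a polynomial description, given in Section \ref{s:poly}, of the action of a pro--$p$ subgroup on adjacent residues. The spectral gap of $X$ then forces $\G\cap Q_R$ to be normal in $\G$, and hence trivial.

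\subsection{Lattices of minimal covolume}

Write $W(t)=\sum_{w\in W}t^{\ell(w)}$ for the growth series of $W$, and similarly for $W_J$. For $J$ spherical, the negative parabolic subgroup $P_J^-$ of $\Lambda$ is a non-cocompact lattice in $G$ \cite{CG,R1}. We show that no lattice has smaller covolume than the best of these.

\begin{theorem}\label{t:min}
Assume \eqref{e:hyp}. Then
\[
\min\{\mu(\G\bs G)\mid \G\text{ a lattice in }G\}=\frac{W(q^{-1})}{|T|\,\max_J W_J(q)},
\]
where $J$ runs over the spherical subsets of $S$. The minimum is attained by $P_J^-$ whenever $J$ maximises $W_J(q)$, and it is less than $2|T|^{-1}q^{-N}$. Every lattice of covolume less than $2|T|^{-1}q^{-N}$ is non-cocompact, and has the same covolume as $P_J^-$ for some spherical $J$ with $N_J=N$.
\end{theorem}

For $W$ infinite dihedral, the right-hand side becomes, after a change of normalisation, the value obtained conditionally in \cite[Theorem 1.5]{CT}. For $A$ of untwisted affine type, Theorem \ref{t:min} gives a new proof, valid for $p\ge5$ and $q\ge 36n^2$, that $\mathcal{G}(\F_q[t])$ has minimal covolume in the simply connected Chevalley group $\mathcal{G}(K)$. The original proof \cite{SG} goes through arithmeticity and Prasad's volume formula, and yields more precise information in that case. We prove Theorem \ref{t:min} in Section \ref{s:min}.

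\subsection{Closed subgroups of finite covolume}

Our arguments do not use discreteness until a late stage, and so they also apply to closed subgroups. Let $G^+$ be the subgroup of $G$ generated by the groups $Q_c$, for $c$ a chamber. It is open, normal and of finite index.

\begin{theorem}\label{t:closed}
Assume \eqref{e:hyp}, and suppose that every proper subset of $S$ is spherical. Then a closed subgroup of finite covolume in $G$ is either a lattice or contains $G^+$.
\end{theorem}

\noindent The hypothesis says that $W$ is affine or compact hyperbolic. For algebraic groups, results of this kind go back to Prasad \cite{Pr}. It follows, for instance, that in these groups the commensurator of a lattice is either itself a lattice or has closure containing $G^+$. Theorem \ref{t:closed} is proved together with Theorem \ref{t:thick}.

\begin{Remark}
We do not know whether the restrictions on $p$ and $q$ are needed, and our method says nothing about matrices which are not $2$--spherical. We do not claim that the lattices of minimal covolume are unique up to conjugacy.
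\end{Remark}

\section{Preliminaries}\label{s:prelim}

Section \ref{s:KM} fixes notation and lists the facts about Kac--Moody groups that we use. Section \ref{s:vol} concerns covolumes, and Section \ref{s:finite} contains two lemmas on finite groups. Hypothesis \eqref{e:hyp} is in force from now on.

\subsection{Kac--Moody groups and their buildings}\label{s:KM}

General references are \cite{AB} for buildings, \cite{Ma,R2} for Kac--Moody groups and \cite{CR,RR} for the completion.

Let $\Phi=\Phi^+\sqcup\Phi^-$ be the set of real roots, with simple roots $\alpha_i$ and simple reflections $s_i$, so that $a_{ij}=\la\alpha_j,\alpha_i^\vee\ra$. The root groups are $U_\alpha=\{x_\alpha(t)\mid t\in\F_q\}$. We identify $X$ with its set of chambers, and write $\delta$ for the Weyl distance, $d$ for the gallery distance, $c_0$ for the standard chamber and $\Sigma=Wc_0$ for the standard apartment. The $J$--residue of a chamber $c$ is $R_J(c)$, and its $i$--panel is $\pi_i(c)$. Chambers and panels count as spherical residues.

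\begin{enumerate}
\item[(K1)] The group $G$ is transitive on chambers, and the stabiliser of $c_0$ is $B=T\ltimes U$. Here $T$ is finite abelian of exponent dividing $q-1$, fixes $\Sigma$ pointwise and acts on $U_\alpha$ through $\alpha$. The group $U=Q_{c_0}$ is the closure of $U\cap\Lambda=\la U_\alpha\mid\alpha\in\Phi^+\ra$. It is open and pro--$p$, acts faithfully on $X$, and is transitive on the $q^{\ell(w)}$ chambers at Weyl distance $w$ from $c_0$.

\item[(K2)] For any $J\subseteq S$, the groups $U_\alpha$ with $\alpha\in\Phi^+\setminus\Phi_J$ fix $R_J(c_0)$ pointwise. If $J$ is spherical, the stabiliser of $R_J(c_0)$ is $L_J\ltimes Q_J$, where $Q_J=Q_{R_J(c_0)}$, the group $L_J=TM_J$ is finite, and $M_J=\la U_\alpha\mid\alpha\in\Phi_J\ra$. Moreover $U=U_J\ltimes Q_J$, where $U_J=\la U_\alpha\mid\alpha\in\Phi_J^+\ra$ has order $q^{N_J}$ and acts faithfully on $R_J(c_0)$. The group $Q_J\cap\Lambda$ is generated by the $U_J$--conjugates of the $U_\alpha$ with $\alpha\in\Phi^+\setminus\Phi_J$.

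\item[(K3)] Since $A$ is $2$--spherical and $q\ge4$, the group $U\cap\Lambda$ is generated by the simple root groups $U_{\alpha_i}$ \cite{AM}. The same holds for each $U_J$, with $i\in J$.

\item[(K4)] The negative Borel subgroup of $\Lambda$ acts on $X$ with strict fundamental domain $\Sigma$, and the stabiliser of $wc_0$ has order $|T|q^{\ell(w)}$. For $J$ spherical, this subgroup has index $W_J(q)$ in $P_J^-$.
\end{enumerate}

We abbreviate $Q_{\{i\}}$ to $Q_i$, and so on. Let $\chi_i:U\to U/Q_i\cong\F_q$ be the natural homomorphism. The stabiliser of a panel $\pi$ acts on its $q+1$ chambers as a subgroup of $PGL_2(q)$ acts on the projective line. For $c\in\pi$, the group $Q_c$ induces the unipotent group of order $q$ which fixes $c$, with kernel $Q_\pi$.

Let ${}^JW$ be the set of elements $w$ of minimal length in $W_Jw$. By (K4),
\begin{equation}\label{e:parabolic}
\mu(P_J^-\bs G)=\frac{W(q^{-1})}{|T|\,W_J(q)}=\frac1{|T|}\sum_{w\in{}^JW}q^{-N_J-\ell(w)}<\frac{2}{|T|q^{N_J}},
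\end{equation}
where the inequality holds because $W$ has at most $n^k$ elements of length $k$.

\subsection{Covolumes}\label{s:vol}

The group $G$ is generated by compact subgroups, so it is unimodular. Let $H$ be a closed unimodular subgroup with Haar measure $\nu$, taken to be counting measure if $H$ is discrete. For an $H$--invariant set $\cA$ of chambers put
\[
\vol_H(\cA)=\sum_{c\in H\bs\cA}\nu(H_c)^{-1}.
\]
A closed subgroup $H$ has finite covolume if and only if it is unimodular and $\vol_H(X)<\infty$. If $H'$ is an open subgroup of $H$, equipped with the restriction of $\nu$, then $\vol_{H'}(X)=[H:H']\vol_H(X)$.

Let $\ell^2(H\bs X)$ be the space of $H$--invariant functions on $X$ which are square-summable for the weights $\nu(H_c)^{-1}$. If $R$ is a spherical residue and $c\in R$, then $\nu(H_c)^{-1}=|H_R\cdot c|/\nu(H_R)$. Hence, for $J$ spherical, $\ell^2(H\bs X)$ is the orthogonal sum, over representatives $R$ of the orbits of $J$--residues, of the spaces of $H_R$--invariant functions on $R$, each with a multiple of the standard inner product. In particular the operator $E_i$ which averages over $i$--panels is an orthogonal projection, and it preserves integrals.

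\subsection{Finite groups}\label{s:finite}

\begin{lemma}\label{l:torus}
\begin{enumerate}
\item An additive subgroup of $\F_q$ which is invariant under a subgroup of index at most $3$ in $\F_q^*$ is either $0$ or $\F_q$.
\item Let $\beta,\beta'$ be non-proportional roots in a $W$--conjugate of some $\Phi_{\{i,j\}}$. Then the subgroup of $T$ generated by $\beta^\vee(\F_q^*)$ and $\beta'^\vee(\F_q^*)$ contains an element $t$ with $\beta(t)=1$ and $\beta'(t)\ne1$.
\end{enumerate}
\end{lemma}

\begin{proof}
A non-zero subgroup as in (1) has more than $q/3>q/p$ elements. For (2), the cocharacter $y=2\beta'^\vee-\la\beta,\beta'^\vee\ra\beta^\vee$ satisfies $\la\beta,y\ra=0$ and $1\le\la\beta',y\ra\le4$. Evaluate it at a generator of $\F_q^*$.
\end{proof}

Given $H\le PGL_2(q)$, call a point of the projective line \emph{special} if it is fixed by an element of $H$ of order $p$.

\begin{lemma}\label{l:Dickson}
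Suppose that $H\le PGL_2(q)$ does not contain $PSL_2(q)$.
\begin{enumerate}
\item There are at most $\sqrt q+1$ special points.
\item If three non-special points have stabilisers of order at least $(q-1)/3$, then $H$ has a normal subgroup of order $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Dickson's classification \cite{Di}, remembering that $p\ge5$. There are three cases.

If $p\nmid|H|$, then $H$ is cyclic, dihedral or of order at most $60$. There are no special points, and since $(q-1)/3>60$, at most two points have stabilisers of order at least $(q-1)/3$.

If $H$ is isomorphic to $PSL_2(q_0)$ or $PGL_2(q_0)$ for a proper subfield $\F_{q_0}$, there are $q_0+1\le\sqrt q+1$ special points. The stabiliser of any other point is a cyclic $p'$--group, so has order at most $q_0+1<(q-1)/3$.

Otherwise $H$ has a non-trivial normal Sylow $p$--subgroup, whose fixed point is the only special point. This subgroup is a group of translations of $\F_q$, and the stabiliser of a non-special point acts faithfully on it by scalars. Part (2) now follows from Lemma \ref{l:torus}(1).
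\end{proof}

\section{The action on adjacent residues}\label{s:poly}

Fix a non-empty spherical subset $J$ and an index $j\notin J$. The chambers of $\pi_j(c_0)$ other than $s_jc_0$ are
\[
c_t=x_{-\alpha_j}(t)c_0,\qquad t\in\F_q.
\]
For $u\in Q_j$ and $t\in\F_q$, let $\theta_u(t)\in U_J$ be the image of $x_{-\alpha_j}(-t)\,u\,x_{-\alpha_j}(t)$ under the projection $U\to U_J$. This element records the action of $u$ on the residue $R_J(c_t)$. The map $u\mapsto\theta_u(t)$ is a homomorphism with kernel $Q_j\cap Q_{R_J(c_t)}$.

Since $p\ge5$, the centre $Z_J$ of $U_J$ is the direct product of the groups $U_\gamma$, where $\gamma$ runs over the highest roots of the irreducible components of $\Phi_J$ \cite[Theorem 3.3.1]{GLS}. We regard $Z_J$ as an $\F_q$--vector space, with one coordinate for each such $\gamma$.

\begin{prop}\label{p:poly}
Let $u\in Q_j$, and suppose that $\theta_u(t)\in Z_J$ for all $t\in\F_q$.
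\begin{enumerate}
\item The $\gamma$--coordinate of $\theta_u$ is a polynomial in $t$ of degree at most $-\la\gamma,\alpha_j^\vee\ra$.
\item If moreover $u\in Q_J$, and $gug^{-1}\in Q_j$ for all $g\in M_J$, then these polynomials have no linear term.
\end{enumerate}
\end{prop}

\begin{proof}
The function $\theta_u$ and the hypotheses of (2) depend only on the coset of $u$ modulo an open subgroup, so we may assume that $u\in\Lambda$. The statement then involves only the subgroup generated by the root groups, and modulo its centre this subgroup does not depend on the root datum. We may therefore suppose that the cocharacter lattice contains elements $d_i$, $i\in S$, with $\la\alpha_k,d_i\ra=\delta_{ik}$.

We use the adjoint representation of $\Lambda$ on $\fg=\fg_\Z\otimes\F_q$, where $\fg_\Z$ is Tits' integral form of the Kac--Moody algebra (see \cite[Chapter 7]{Ma}). Thus $x_\alpha(t)$ acts as $\sum_l t^l(\ad e_\alpha)^{(l)}$, where $e_\alpha$ spans the real root space $\fg_{\Z,\alpha}$ and the superscript denotes a divided power. For $\xi\in\fg$ we write $\xi_\beta$ for the component in $\fg_\beta$.

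(1) Let $f(t)$ be the $\gamma$--coordinate of $\theta_u(t)$. A real root is not divisible by $p$ in the root lattice, so there is $i\in J$ such that $d=d_i$ satisfies $\gamma(d)\ne0$ in $\F_q$. Also $\alpha_j(d)=0$, so $U_{-\alpha_j}$ fixes $d$. For $v\in U\cap\Lambda$, the components $(\Ad(v)d)_\beta$ with $\beta\in\Phi_J^+$ depend only on the image of $v$ in $U_J$. Apply this to $v=x_{-\alpha_j}(-t)ux_{-\alpha_j}(t)$, and put $\xi=\Ad(u)d$. Comparing $\gamma$--components, we get
\begin{equation}\label{e:poly}
-\gamma(d)f(t)\,e_\gamma=\sum_{l\ge0}(-t)^l(\ad e_{-\alpha_j})^{(l)}\xi_{\gamma+l\alpha_j}.
\end{equation}
As $\gamma-\alpha_j$ is not a root, $\gamma+l\alpha_j$ is a root only for $l\le-\la\gamma,\alpha_j^\vee\ra$. This proves (1).

(2) Let $\mathfrak{l}$ be the sum of the Cartan subalgebra and the $\fg_\beta$ with $\beta\in\Phi_J$. Let $\fg^1$ be the sum of the $\fg_\beta$ with $\beta\in\alpha_j+\sum_{i\in J}\Z_{\ge0}\alpha_i$, and let $\mathfrak{r}$ be the sum of the remaining positive root spaces, real or imaginary. These three spaces are $M_J$--invariant. The group $Q_J\cap\Lambda$ preserves $\mathfrak r$ and acts trivially on $(\fg^1\oplus\mathfrak r)/\mathfrak r$.

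We claim that there is a homomorphism $Y:Q_J\cap\Lambda\to\fg^1$ such that
\[
\Ad(v)y\equiv y+[Y(v),y]\pmod{\mathfrak r}\qquad\text{for all }y\in\mathfrak l.
\]
Indeed, modulo $\mathfrak r$ the restriction of $\Ad(v)-1$ to $\mathfrak l$ depends additively on $v$. For a generator $v=gx_\beta(a)g^{-1}$ as in (K2), the formula holds with $Y(v)=\Ad(g)ae_\beta$ if $e_\beta\in\fg^1$, and with $Y(v)=0$ otherwise. Taking $y=d_j$, which is fixed by $M_J$, shows that $Y(v)$ is unique and that $Y$ is $M_J$--equivariant. Checking on the same generators gives $Y(v)_{\alpha_j}=\chi_j(v)e_{\alpha_j}$.

Put $\eta=Y(u)$. The hypothesis of (2) says that
\begin{equation}\label{e:vanish}
(\Ad(g)\eta)_{\alpha_j}=0\qquad\text{for all }g\in M_J.
\end{equation}
Since $\xi_{\gamma+\alpha_j}=-\gamma(d)\eta_{\gamma+\alpha_j}$, by \eqref{e:poly} it suffices to prove that $[e_{-\alpha_j},\eta_{\gamma+\alpha_j}]=0$. We treat the two alternatives in \eqref{e:hyp} separately.

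Suppose that $p\ge4h$. Over $\mathbb C$, the space corresponding to $\fg^1$ is an integrable module for the semisimple Lie algebra of type $J$, generated by the lowest weight vector $e_{\alpha_j}$. So it is finite-dimensional and irreducible. Its highest weight $\lambda$ takes values at most $3$ on the simple coroots, whence $\la\lambda+\rho,\beta^\vee\ra\le4(h-1)<p$ for all $\beta\in\Phi_J^+$. Its reduction $\fg^1$ is therefore a simple module for the algebraic group of type $J$ \cite[II.5.6]{J}. As $\lambda$ is $p$--restricted, $\fg^1$ remains irreducible under the finite group $M_J$, by Steinberg's restriction theorem \cite{St}. By \eqref{e:vanish} the submodule generated by $\eta$ is proper, so $\eta=0$.

Suppose instead that $A$ is symmetrisable. Taking $g=x_{-\gamma}(s)$ in \eqref{e:vanish} gives a polynomial in $s$ which vanishes on $\F_q$. Its degree is at most $-\la\alpha_j,\gamma^\vee\ra\le3(h-1)$, which is less than $q$ because $h\le\max(30,2n)$. So its linear coefficient $[e_{-\gamma},\eta_{\gamma+\alpha_j}]$ is zero. For $z\in\fg_{\Z,\gamma+\alpha_j}$ define integers $a(z)$ and $b(z)$ by
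\[
[e_{-\gamma},z]=a(z)e_{\alpha_j},\qquad [e_{-\alpha_j},z]=b(z)e_\gamma.
\]
The invariant form \cite[Theorem 2.2]{Kac} satisfies $(e_\alpha,e_{-\alpha})=\pm2/(\alpha,\alpha)$ for real $\alpha$, and its invariance gives $a(z)(e_{\alpha_j},e_{-\alpha_j})=-b(z)(e_\gamma,e_{-\gamma})$. Hence $b=\pm a\cdot(\gamma,\gamma)/(\alpha_j,\alpha_j)$. The diagram is connected and $2$--spherical, so this ratio of squared lengths is a product of integer powers of $2$ and $3$. Thus $a$ and $b$ have the same kernel modulo $p$, and $[e_{-\alpha_j},\eta_{\gamma+\alpha_j}]=0$.
\end{proof}

\section{Expansion and normal subgroups}\label{s:global}

We need two global facts about $X$. The first is a form of the spectral gap behind property (T) for $G$, which is due to Dymara and Januszkiewicz \cite{DJ}. We include a short proof, using a standard inequality for sums of projections (compare \cite{FNW}), in order to have explicit constants.

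\begin{lemma}\label{l:gap}
Let $H$ be a closed unimodular subgroup of $G$ and let $0<\ep<2/(3n)$. Let $\cA$ be a non-empty $H$--invariant set of chambers with $\vol_H(\cA)<\infty$. Suppose that every panel meeting $\cA$ has a proportion at least $1-\ep$ of its chambers in $\cA$. Then $\vol_H(X)<\infty$ and
\[
\vol_H(\cA)\ge\left(1-\tfrac32n\ep\right)\vol_H(X).
\]
\end{lemma}

\begin{proof}
On $\ell^2(H\bs X)$ put $D_i=1-E_i$ and $\Delta=\sum_iD_i$. A residue of type $\{i,k\}$ is a generalised $m$--gon of order $(q,q)$, with $m\in\{2,3,4,6\}$. The adjacency eigenvalues of its incidence graph, other than $q+1$, are at most $\sqrt{3q}$ \cite{FH}. On this residue the non-zero eigenvalues of $E_i+E_k$ have the form $1+x/(q+1)$, with $x$ an adjacency eigenvalue. So by Section \ref{s:vol} the spectrum of $D_i+D_k$ lies in $\{0\}\cup[1-\lambda,2]$, where $\lambda=\sqrt{3/q}$. Hence
\[
D_iD_k+D_kD_i=(D_i+D_k)^2-(D_i+D_k)\ge-\lambda(D_i+D_k).
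\]
Summing over pairs gives $\Delta^2\ge(1-(n-1)\lambda)\Delta\ge\frac23\Delta$. Thus the spectrum of $\Delta$ lies in $\{0\}\cup[\frac23,\infty)$. As $X$ is connected, $\ker\Delta$ consists of constant functions.

Let $f$ be the indicator function of $\cA$ and $f_0$ its projection to $\ker\Delta$. By hypothesis $\la f,D_if\ra\le\ep\|f\|^2$ for each $i$, so $\frac23\|f-f_0\|^2\le n\ep\|f\|^2$. Therefore $\|f_0\|^2\ge(1-\frac32n\ep)\|f\|^2>0$. It follows that $\vol_H(X)$ is finite, and then $\|f_0\|^2=\vol_H(\cA)^2/\vol_H(X)$, which gives the result.
\end{proof}

The second fact is of Borel density type. Much more general statements are proved by Caprace and Monod \cite{CM}.

\begin{lemma}\label{l:normal}
Let $H$ be a closed subgroup of finite covolume in $G$. If a subgroup $O\le Q_c$, for some chamber $c$, is normalised by $H$, then $O=1$.
\end{lemma}

\begin{proof}
Let $\mathcal{F}$ be the set of chambers fixed by $O$. It is non-empty and $H$--invariant, and $O\le Q_z$ for all $z\in\mathcal F$. By (K1) it suffices to show that $\mathcal F=X$. If not, there is a type $i$ for which the set $\cA$ of chambers outside $\mathcal F$ that are $i$--adjacent to a chamber of $\mathcal F$ is non-empty. Let $x\in\cA$. Then $O$ stabilises $\pi_i(x)$ and fixes exactly one of its chambers, which must be the projection to $\pi_i(x)$ of every $z\in\mathcal F$. Hence $\delta(x,z)^{-1}\alpha_i<0$ for all $z\in\mathcal F$.

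The orbit $W\alpha_i$ spans the root space, because the diagram is connected. Since $W$ is infinite and acts faithfully, this orbit is infinite, and it is closed under negation. So for any $k$ we can find $w\in W$ such that $\beta=w^{-1}\alpha_i$ is positive and is made negative by no element of length at most $k$. Suppose that $x\in\cA$, $\delta(x,y)=w$ and $z\in\mathcal F$, and put $v=\delta(x,z)$. Then $v^{-1}w\beta<0$. Retractions do not increase distances, so $d(y,z)\ge\ell(v^{-1}w)>k$. Thus $y$ lies in the set $\mathcal{B}_k$ of chambers at distance more than $k$ from $\mathcal F$.

The operator which averages a function over the chambers at Weyl distance $w$ is a product of operators $((q+1)E_l-1)/q$, so it preserves integrals. It takes the indicator function of $\mathcal B_k$ to a non-negative function equal to $1$ on $\cA$. Hence $\vol_H(\mathcal B_k)\ge\vol_H(\cA)>0$ for all $k$. But the sets $\mathcal B_k$ decrease to the empty set and $\vol_H(X)<\infty$, a contradiction.
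\end{proof}

\section{The thick part}\label{s:thick}

In this section $\G$ is a closed subgroup of finite covolume in $G$, with Haar measure $\nu$. We define $J$ and $\cC$ in Section \ref{s:minimal}, study the $J$--residues of $\cC$ in Sections \ref{s:full} and \ref{s:constant}, and prove Theorems \ref{t:thick} and \ref{t:closed} and Corollary \ref{c:KM} in Section \ref{s:conclusion}. For a spherical residue $R$ we write
\[
F(R)=\G\cap Q_R.
\]
We conjugate $\G$ freely in order to put a given chamber in standard position.

\subsection{Minimal chambers}\label{s:minimal}

Let $\pi$ be a panel, and let $\G^\pi\le PGL_2(q)$ be the group induced on it by $\G_\pi$. We say that $\pi$ is \emph{full} if $\G^\pi$ contains $PSL_2(q)$. If $g\in\G_\pi$ induces an element of order $p$ fixing $c\in\pi$, then $g^{1-q}$ lies in $F(c)$ and induces the same element. So $F(c)/F(\pi)$ is the group of unipotent elements of $\G^\pi$ fixing $c$. In particular, $c$ is special for $\G^\pi$ if and only if $F(c)\ne F(\pi)$.

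Since $\nu(\G_c)\le|T|\nu(F(c))$ and $\vol_\G(X)<\infty$, only finitely many orbits of chambers have $\nu(F(c))$ below any given bound. Call $c$ \emph{minimal} if $\nu(F(c))$ is as small as possible, and put
\[
J(c)=\{i\in S\mid F(c)\ne F(\pi_i(c))\}.
\]
Among the sets $J(c)$ with $c$ minimal, fix one of largest cardinality and call it $J$. Define
\[
\cC=\{c\in X\mid c\text{ is minimal and }J(c)=J\}.
\]
This set is non-empty and $\G$--invariant.

\begin{lemma}\label{l:dense}
Let $c\in\cC$.
\begin{enumerate}
\item If $i\in J$, then $\pi_i(c)$ is full and contained in $\cC$. Hence $R_J(c)\subseteq\cC$.
\item If $j\notin J$, then $\pi_j(c)$ is not full, and at most $\frac32\sqrt q$ of its chambers lie outside $\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\pi=\pi_i(c)$ had a non-special chamber $x$, then $F(x)=F(\pi)$ would be a proper open subgroup of $F(c)$, contrary to minimality. So all chambers of $\pi$ are special, and $\pi$ is full by Lemma \ref{l:Dickson}(1). In particular $\G_\pi$ is transitive on $\pi$.

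(2) The chamber $c$ is not special in $\pi=\pi_j(c)$, so $\pi$ is not full. Each non-special $x\in\pi$ has $F(x)=F(\pi)=F(c)$, and is thus minimal. Take $c=c_0$. For each $i\in J$ choose $u_i\in F(c)\le Q_j$ with $\chi_i(u_i)\ne0$. By Proposition \ref{p:poly}(1), applied to the subset $\{i\}$, the action of $u_i$ on $\pi_i(c_t)$ is given by a polynomial in $t$ of degree at most $3$, and this polynomial is non-zero at $t=0$. If $c_t$ is non-special and none of these polynomials vanishes at $t$, then $J(c_t)\supseteq J$, so $c_t\in\cC$ by the choice of $J$. Counting also $s_jc_0$, the number of exceptions is at most $(\sqrt q+1)+3(n-1)+1\le\frac32\sqrt q$.
\end{proof}

\subsection{The action on a $J$--residue}\label{s:full}

The use of the Frattini quotient in the next proof is suggested by \cite{CRe}.

\begin{lemma}\label{l:full}
Suppose that $c_0\in\cC$.
\begin{enumerate}
\item The image of $\G_{c_0}$ in $B/U=T$ contains $\alpha_i^\vee(\F_q^*)$ for each $i\in J$.
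\item The groups $F(c_0)$ and $U$ induce the same group of permutations of $R_J(c_0)$.
\item If $\G$ is discrete, then $J$ is spherical.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $H$ be the image in $L_i$ of the stabiliser in $\G$ of $\pi_i(c_0)$. Then $[H,H]$ lies in $M_i$ and, the panel being full, maps onto $M_i/Z(M_i)\cong PSL_2(q)$. As $M_i$ is perfect, $[H,H]=M_i$, and this group contains $\alpha_i^\vee(\F_q^*)$.

(2) Let $T_J$ be the group generated by the $\alpha_i^\vee(\F_q^*)$ with $i\in J$, and consider $\chi=(\chi_i)_{i\in J}:U\to\F_q^J$. By (1), $\chi(F(c_0))$ is an $\F_pT_J$--submodule of $\F_q^J$, where $T_J$ acts on the $i$th factor through $\alpha_i$. By Lemma \ref{l:torus} these factors are simple and pairwise non-isomorphic. The submodule projects non-trivially to each of them, so $\chi(F(c_0))=\F_q^J$.

Let $\overline U$ be the pro--$p$ group induced by $U$ on $R_J(c_0)$. By (K2) and (K3) it is topologically generated by the images of the $U_{\alpha_i}$ with $i\in J$, so its Frattini quotient has order at most $q^{|J|}$. Since $\chi$ factors through $\overline U$, it identifies this quotient with $\F_q^J$. The image of the compact group $F(c_0)$ is therefore all of $\overline U$.

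(3) If $\G$ is discrete then $\overline U$ is finite, by (2). It has an orbit of size $q^{\ell(w)}$ for each $w\in W_J$, so $W_J$ is finite.
\end{proof}

\subsection{Passing to an adjacent residue}\label{s:constant}

We now assume that $J$ is spherical. The following proposition is the main step.

\begin{prop}\label{p:constant}
If $c$ and $c'$ are adjacent chambers in $\cC$, then $F(R_J(c))=F(R_J(c'))$.
\end{prop}

\begin{proof}
We may assume that $c$ and $c'$ lie in a panel $\pi$ of type $j\notin J$, and that $c=c_0$. Put $F=F(c)=F(\pi)$ and $O=F(R_J(c))$. By symmetry it is enough to show that $O\le F(R_J(c'))$.

Suppose first that $a_{ij}=0$ for all $i\in J$. Then $I=J\cup\{j\}$ is spherical and $U_I=U_J\times U_{\alpha_j}$. So $O\le Q_J\cap Q_j=Q_I$, and $Q_I$ is contained in $Q_{R_J(c')}$.

Suppose now that $a_{ij}\ne0$ for some $i\in J$. By Lemma \ref{l:full}(1), each chamber of $\cC\cap\pi$ has a stabiliser of order at least $(q-1)/3$ in $\G^\pi$. These chambers are non-special, and there are more than two of them. So by Lemma \ref{l:Dickson}(2) the panel $\pi$ has a unique special chamber $c^*$, and $F(c^*)$ is transitive on the others. After conjugating by an element of $U$ we may assume that $c^*=s_jc_0$. All the chambers $c_t$ then lie in $\cC$, and $c'$ is one of them. Moreover, as $Q_{c^*}=U_{-\alpha_j}\ltimes Q_j$, there is an element
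\[
r=x_{-\alpha_j}(1)\,v\in F(c^*),\qquad\text{with }v\in Q_j.
\]
It normalises $F$, and for $u\in F$ we have
\begin{equation}\label{e:shift}
\theta_{r^{-1}ur}(t)=\theta_v(t)^{-1}\,\theta_u(t+1)\,\theta_v(t).
\end{equation}

Note that $F(R_J(c_t))=\{u\in F\mid\theta_u(t)=1\}$. Let $O_0$ be the intersection of these subgroups over all $t$. We must show that $O=O_0$, so assume not. Then $O/O_0$ is a non-trivial normal subgroup of the finite $p$--group $F/O_0$, and there is $u\in O\setminus O_0$ whose image in $F/O_0$ is central. By Lemma \ref{l:full}(2), applied at $c_t$, evaluation of $\theta$ at $t$ maps $F$ onto $U_J$. Hence $\theta_u(t)\in Z_J$ for all $t$.

Let $\cP$ be the set of those functions $\theta_y$, with $y\in F$, which take all their values in $Z_J$. It is an $\F_p$--vector space. By Proposition \ref{p:poly}(1) it consists of polynomial maps of degree at most $\kappa<p$. By \eqref{e:shift} it is invariant under the difference operator $\partial f(t)=f(t+1)-f(t)$. On polynomials of degree less than $p$ we have
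\[
\frac{d}{dt}=\sum_{k=1}^{p-1}\frac{(-1)^{k-1}}{k}\,\partial^k,
\]
so $\cP$ is closed under differentiation.

The element $\theta_u$ of $\cP$ is non-zero and vanishes at $0$, to some exact order $l$ with $1\le l<p$. Its $(l-1)$th derivative is $\theta_y$ for some $y\in F$. This polynomial map vanishes at $0$, so $y\in O$, and it has a non-zero linear term. On the other hand, every chamber $x$ of $R_J(c)$ lies in $\cC$, so that $O\le F(x)=F(\pi_j(x))$. This says that all $M_J$--conjugates of $y$ lie in $Q_j$, and we have a contradiction with Proposition \ref{p:poly}(2).
\end{proof}

\subsection{Proofs of the main results}\label{s:conclusion}

\begin{prop}\label{p:thick}
The set $\cC$ is gallery-connected, and $\vol_\G(\cC)\ge(1-3n/\sqrt q)\vol_\G(X)$. If $J$ is spherical, then $F(R)=1$ for every $J$--residue $R\subseteq\cC$.
\end{prop}

\begin{proof}
Let $\cC'$ be a connected component of $\cC$ and let $\G'$ be its stabiliser in $\G$. Any element of $\G$ which takes one chamber of $\cC'$ into $\cC'$ lies in $\G'$. So $\G'$ is open in $\G$, and $\vol_{\G'}(\cC')=\vol_\G(\G\cC')\le\vol_\G(X)$. By Lemma \ref{l:dense} we may apply Lemma \ref{l:gap} to $\G'$ and $\cC'$ with $\ep=3/(2\sqrt q)$. This gives
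\[
\vol_\G(\G\cC')\ge\Bigl(1-\frac{9n}{4\sqrt q}\Bigr)[\G:\G']\vol_\G(X)\ge\frac58[\G:\G']\vol_\G(X).
\]
Hence $\G'=\G$, and $\cC'$ carries more than half of the total volume. As this holds for every component, $\cC=\cC'$, and the volume estimate follows.

If $J$ is spherical then, by Proposition \ref{p:constant}, the group $F(R)$ is the same for all $J$--residues $R\subseteq\cC$. It is therefore normal in $\G$, and it is trivial by Lemma \ref{l:normal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:thick}]
The set $J$ is spherical by Lemma \ref{l:full}(3), and $\cC$ is a union of $J$--residues by Lemma \ref{l:dense}(1). If $R\subseteq\cC$ is a $J$--residue, then by Lemma \ref{l:full}(2) the image of $\G_R$ in $G_R/Q_R$ contains $Q_c/Q_R$ for every $c\in R$. These are the Sylow $p$--subgroups of $G_R/Q_R$. The remaining assertions are in Proposition \ref{p:thick}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:KM}]
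For (1), take $V$ to be the intersection of the $Q_I$ over all spherical $I$, and conjugate $\G$ so that $c_0\in\cC$. For $c\in\cC$ we have $|F(c)|=q^{N_J}$, so $|\G_c|\le M:=|T|q^N$, which gives (2).

It also follows that $\G$ has $m\le M\mu(\G\bs G)$ orbits on $\cC$. Regard $\cC$ as a connected graph of valency at most $nq$, and choose a connected set of $m$ orbit representatives. Then $\G$ is generated by their stabilisers, together with one element for each edge leaving this set. So $m(nq+\log_2M)$ generators suffice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:closed}]
If $J$ is spherical, then for $c\in\cC$ the open subgroup $F(R_J(c))$ of $\G$ is trivial, so $\G$ is a lattice. Otherwise $J=S$ and $\cC=X$. By Lemma \ref{l:full}(2) and the faithfulness in (K1), $F(c)=Q_c$ for every chamber $c$. Hence $\G\ge G^+$.
\end{proof}

\section{Minimality of covolume}\label{s:min}

In this section we prove Theorem \ref{t:min}. Let $\G$ be a lattice with
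\begin{equation}\label{e:small}
\mu(\G\bs G)<2|T|^{-1}q^{-N},
\end{equation}
and let $J$ and $\cC$ be as in Section \ref{s:thick}. We will show that the orbits and stabiliser orders of $\G$ on $X$ are those of $P_J^-$.

For $c\in\cC$ we have $|\G_c|=q^{N_J}|T_c|$, where $T_c$ is the image of $\G_c$ in $G_c/Q_c\cong T$. Since $\mu(\G\bs G)\ge|\G_c|^{-1}$, the bound \eqref{e:small} forces $N_J=N$ and $|T_c|=|T|$. Conjugating $\G$, we may assume that $c_0\in\cC$. By the Schur--Zassenhaus theorem, $\G_{c_0}$ contains a complement to $U$ in $B$, and all such complements are conjugate under $U$. So we may also assume that $T\le\G$.

In each panel of $\Sigma$, the group $T$ fixes only the two chambers lying in $\Sigma$. The set of chambers fixed by $T$ is convex, so it is exactly $\Sigma$.

Call a pair $(w,i)\in W\times S$ \emph{active} if $F(wc_0)\ne F(\pi_i(wc_0))$. The quotient of these two groups is a $T$--invariant subgroup of $U_{w\alpha_i}$. So if $(w,i)$ is active, the quotient has order $q$, by Lemma \ref{l:torus}(1).

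\begin{lemma}\label{l:active}
The pair $(w,i)$ is active if and only if $w\alpha_i\in\Phi^-\cup\Phi_J$.
\end{lemma}

\begin{proof}
We prove the statement for $(w,i)$ and $(ws_i,i)$ together, assuming that $\ell(ws_i)>\ell(w)$, by induction on $\ell(w)$.

Let $w=1$ and $\pi=\pi_i(c_0)$. If $i\in J$ then $\pi$ is full and both pairs are active. If $i\notin J$ then $(1,i)$ is not active. Each $c\in\cC\cap\pi$ has $|T_c|=|T|$, so its stabiliser in $\G^\pi$ has order at least $(q-1)/2$. By Lemmas \ref{l:dense}(2) and \ref{l:Dickson}(2), $\pi$ has a unique special chamber. This chamber is fixed by $T$ and is not $c_0$, so it is $s_ic_0$. Thus $(s_i,i)$ is active.

Now let $w\ne1$. Choose $k$ with $\ell(ws_k)<\ell(w)$, put $I=\{i,k\}$, and let $v$ be the shortest element of $wW_I$, so that $\ell(v)<\ell(w)$. The roots $\beta_i=v\alpha_i$ and $\beta_k=v\alpha_k$ are positive, and form a base of the finite root system $\Psi=v\Phi_I$. Let $R=R_I(wc_0)$, and let $H$ be the image of $\G_R$ in
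\[
L=G_R/Q_R\cong\la T,U_\beta\mid\beta\in\Psi\ra.
\]
Then $H$ contains $T$.

Let $x\in vW_I$ and $l\in I$, and put $\beta=x\alpha_l$. We claim that $(x,l)$ is active if and only if $U_\beta\le H$. The image of $F(xc_0)$ in $L$ is $H\cap U'$, where $U'=Q_{xc_0}/Q_R$ is the product of the root groups for a positive system of $\Psi$ in which $\beta$ is simple. So if $U_\beta\le H$, the pair is active. Conversely, if it is active then $H\cap U'$ maps onto the quotient $U_\beta$ of $U'$. Let $T_\beta$ be the kernel of $\beta$ on $T$. By coprime action, the centraliser of $T_\beta$ in $H\cap U'$ also maps onto $U_\beta$. By Lemma \ref{l:torus}(2), the centraliser of $T_\beta$ in $U'$ is $U_\beta$ itself. Hence $U_\beta\le H$, as claimed.

By the induction hypothesis for $(vs_i,i)$ and $(vs_k,k)$, the group $H$ contains $U_{-\beta_i}$ and $U_{-\beta_k}$. So by (K3) it contains the Borel subgroup of $L$ corresponding to $\Psi\cap\Phi^-$, and is a parabolic subgroup of $L$. By the induction hypothesis for $(v,i)$ and $(v,k)$, the simple roots of its Levi factor are those of $\beta_i,\beta_k$ which lie in $\Phi_J$. A non-negative combination of positive roots is supported on $J$ if and only if each root occurring in it is. Therefore, for $\beta\in\Psi$, we have $U_\beta\le H$ if and only if $\beta\in\Phi^-\cup\Phi_J$. The claim now completes the induction.
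\end{proof}

\begin{proof}[Proof of Theorem \ref{t:min}]
Let $\G$ satisfy \eqref{e:small} and be normalised as above. Follow a minimal gallery in $\Sigma$ from $c_0$ to $wc_0$. By Lemma \ref{l:active}, the order of $F$ is unchanged when we cross the wall of a root in $\Phi_J$, and is multiplied by $q$ when we cross any other wall. Since $T\le\G$, this gives
\begin{equation}\label{e:orders}
|\G_{wc_0}|=|T|\,q^{N+e(w)},\qquad e(w)=|\{\beta\in\Phi^+\setminus\Phi_J\mid w^{-1}\beta<0\}|.
\end{equation}
Here $e(w)=\ell(w)$ for $w\in{}^JW$, and $e(w)=0$ if and only if $w\in W_J$.

Again by Lemma \ref{l:active}, each panel $\pi$ of $\Sigma$ has a chamber $x\in\Sigma$ such that $F(x)$ is transitive on $\pi\setminus\{x\}$. So $\pi\subseteq\G\Sigma$, and since $X$ is connected it follows that $\G\Sigma=X$.

Suppose that $g\in\G$ takes $wc_0$ to $w'c_0$. Then $T$ and $gTg^{-1}$ are complements to $F(w'c_0)$ in $\G_{w'c_0}$. After multiplying $g$ by an element of $F(w'c_0)$, we may assume that it normalises $T$. It then preserves $\Sigma$, and acts on it as $w'w^{-1}$. So the $\G$--orbits meet $\Sigma$ in the orbits of the subgroup $W_\G\le W$ induced by $N_\G(T)$. Since $\G$ is transitive on $R_J(c_0)$ by Lemma \ref{l:dense}(1), we have $W_J\le W_\G$. Comparing stabiliser orders by means of \eqref{e:orders} gives $W_\G\le W_J$.

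Thus the chambers $wc_0$ with $w\in{}^JW$ represent the $\G$--orbits on $X$. There are infinitely many of them, so $\G$ is not cocompact. By \eqref{e:orders} and \eqref{e:parabolic},
\[
\mu(\G\bs G)=\frac1{|T|}\sum_{w\in{}^JW}q^{-N-\ell(w)}=\mu(P_J^-\bs G).
\]
Finally, \eqref{e:parabolic} shows that $P_I^-$ satisfies \eqref{e:small} whenever $N_I=N$. Hence the minimum of the covolumes of all lattices in $G$ exists, and is the least of the numbers $\mu(P_I^-\bs G)=W(q^{-1})/(|T|W_I(q))$ with $I$ spherical.
\end{proof}

\end{document}
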